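\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\tW}{\widetilde{\mathcal W}}
\newcommand{\tH}{\widetilde H}
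\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Fuk}{\operatorname{Fuk}}
\newcommand{\MF}{\operatorname{MF}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Homological mirror symmetry for complete intersections in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Fukaya category of smooth complete intersections of dimension at least two in abelian varieties, in every codimension. When the divisors are multiples of a polarization, it is the category of matrix factorizations of a periodic toric Landau--Ginzburg model divided by a lattice. More generally we treat every complete intersection with a tropical model and every K\"ahler class on the ambient variety. The mirror is then noncommutative in general. This carries the theorem of Morimura--Sibilla--Zhou from algebraic tori to their compact quotients. We obtain bounded pieces of the universal cover by slicing products of pairs of pants, and we glue them equivariantly by a rigidity theorem for the mirror category.
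\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry attaches an algebro-geometric partner to a symplectic manifold, and Kontsevich's homological mirror symmetry (HMS) predicts that the partner determines the Fukaya category. Outside the Calabi--Yau setting the partner is a Landau--Ginzburg (LG) model, that is, a space $Y$ with a function $W$. The prediction is then an equivalence with the category $\MF(Y,W)$ of matrix factorizations. Morimura, Sibilla and Zhou proved such an equivalence for complete intersections in an algebraic torus \cite[Theorem B]{MSZ}, with the toric mirror proposed in \cite{AAK}.

In this article we extend that theorem to the compact quotients of algebraic tori, the abelian varieties. We work in every codimension and allow every K\"ahler class on the ambient variety. The complete intersections are now closed manifolds of general type, and their symplectic forms are not exact.

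\subsection{Fukaya categories and locality}
Seidel proposed to assemble Fukaya categories from those of pairs of pants, with hypersurfaces in abelian varieties in view \cite{Sei2}. An SYZ mirror for these hypersurfaces was constructed in \cite[Theorem 10.4]{AAK}. For closed curves HMS is known by work of Seidel, Efimov and Pascaleff--Sibilla \cite{Sei1,Efi,PS}. On the exact side, pairs of pants were treated in \cite{She,Nad,LP}, very affine hypersurfaces in \cite{Lee,GS}, and very affine complete intersections in \cite{MSZ,Koz}. The opposite direction of HMS, in which the subvariety carries the coherent sheaves, is studied in \cite{AA} for tori and in \cite{Can,ACLL} for theta divisors.

A complete intersection $H$ in an abelian variety is covered by the zero set of some theta functions in an algebraic torus. Bounded pieces of this cover are of the kind considered in \cite{MSZ}. Their theorem does not descend to $H$ as it stands, for three reasons. The cover has no Liouville form, and hence no Liouville skeleton, invariant under the deck group. Descent requires a coherently equivariant equivalence. Finally, one must identify closed Lagrangians on the mirror side and show that they generate.

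\subsection{Main results. Polarized abelian varieties}
Let $\Lambda$ be the Novikov field over $\C$, with variable $T$. Let $(V,\cL)$ be a polarized abelian variety of dimension $n$, and let $m_1,\dots,m_r$ be positive integers.

Take a lattice $N$ of rank $n$ with dual $M$, and a generic positive definite symmetric map $Q\colon N_\R\to M_\R$. Choose a lattice $\Gamma\subset N_\R$ such that $Q\Gamma\subset M$ has the type of $\cL$ as its elementary divisors. Put $Q_i=m_iQ$. For generic $x_i\in N_\R$ the height functions
\begin{equation}\label{eq:heights}
\rho_i(a)=\tfrac12\langle a,Q_i^{-1}a\rangle+\langle a,x_i\rangle,\qquad a\in M,
\end{equation}
define an infinite simplicial fan in $M\oplus\Z^r$ with rays $(a,e_i)$. Let $Y$ be the associated smooth toric stack over $\Lambda$. Its torus has coordinates $y\in M\otimes\mathbb G_m$ and $v_1,\dots,v_r$, and we put $W=v_1+\dots+v_r$. For a homomorphism $\epsilon\colon\Gamma\to M\otimes\{\pm1\}$, let $\Gamma$ act on $Y$ by
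\begin{equation}\label{eq:action}
\gamma\cdot(y,v)=\bigl(\epsilon(\gamma)\,T^{Q\gamma}\,v_1^{Q_1\gamma}\cdots v_r^{Q_r\gamma}\,y,\ v\bigr).
\end{equation}
Near the critical locus of $W$, the quotient $[Y/\Gamma]$ is an $r$-parameter form of Mumford's degeneration.

\begin{mainthm}\label{thm:A}
Let $H=D_1\cap\dots\cap D_r\subset V$ be any transverse intersection of divisors with $[D_i]=m_ic_1(\cL)$ and $n-r\ge2$. Equip it with the restriction of a K\"ahler form in the class $c_1(\cL)$. For some choice of the signs $\epsilon$ there is an equivalence of $\Z/2$-graded $\Lambda$-linear categories
\[
\Fuk(H)\simeq\MF([Y/\Gamma],W).
\]
\end{mainthm}

In particular this covers all smooth complete intersections of dimension at least two in abelian varieties of Picard number one.

\subsection{Main results. Arbitrary K\"ahler classes}
Now let the divisor classes and the K\"ahler class be unrelated. We say that $H$ has a \emph{tropical model} if it deforms to a complete intersection in general position near a maximal degeneration (Definition \ref{def:model}). Such a model gives a toric LG model $(Y,W)$ as above. For each $\sigma\in H^2(V;\Lambda^\times)$ it also gives a twisted category $\MF^\sigma$ of $\Gamma$-equivariant matrix factorizations (Definition \ref{def:MF}). Here $\pi_1(V)$ is an extension of $\Gamma$ by $N$, and the restriction of $\sigma$ to $N$ deforms the torus of $Y$ to a quantum torus.

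\begin{mainthm}\label{thm:B}
Let $H=D_1\cap\dots\cap D_r\subset V$ be a transverse intersection of ample divisors in an abelian variety, with $\dim H\ge2$, which has a tropical model. For every K\"ahler form $\omega$ on $V$ there are a class $\epsilon\in H^2(V;\{\pm1\})$ and an equivalence
\[
\Fuk(H,\omega)\simeq\MF^\sigma,\qquad \sigma=\epsilon\,T^{[\omega]}.
\]
A tropical model exists in each of the following cases.
\begin{enumerate}
\item The classes $[D_i]$ are proportional.
\item The classes $[D_i]$ vanish on a common real subtorus of half the dimension of $V$, and each is divisible by some integer greater than one. Such a subtorus always exists when $r\le2$.
\end{enumerate}
\end{mainthm}

The proof has three steps. First we compute the wrapped Fukaya category of a bounded piece of the cover, keeping track of gradings and of real Lagrangians. A thickening of the piece is a Stein subdomain of a product of pairs of pants, and we find the kernel of Viterbo restriction by an Euler characteristic argument. Next we show that an autoequivalence of the mirror category which fixes the generators is trivial. This makes the equivalence equivariant up to a cocycle of signs. Finally we take orbit categories and apply automatic generation.

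Several ideas are borrowed. Working on abelian covers goes back to \cite{Sei1,She}. Real Lagrangians and their twists were used as generators in \cite{Lee,LP}. Recovering a hypersurface from a larger variety by Viterbo restriction appears in \cite{GJ}. The generation argument is that of Ganatra and Sanda \cite{Gan,San}.

The result has limits. We do not treat curves, and we do not compute the signs $\epsilon$. We also do not reach all complete intersections of non-proportional divisors. Besides the divisibility in case (2), there is a real obstruction: three ample classes need not vanish on a common half-dimensional subtorus (Remark \ref{rem:fail}).

\subsection{Conventions}
All categories are pretriangulated and idempotent complete. A \emph{localization} is a Verdier quotient followed by idempotent completion.

The category $\Fuk(H)$ is split-generated by closed oriented spin Lagrangians $L$ with $\omega(\pi_2(H,L))=0$, carrying unitary local systems, together with the immersed images of such Lagrangians in finite covers of $H$. There are no holomorphic spheres, discs or teardrops, so classical Floer theory applies.

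\section{Review on HMS for pairs of pants}
In this section we set up the local model, over $\Z$ and with all its gradings.

\subsection{$B$-side category}
Call a finite set $I=I_1\sqcup\dots\sqcup I_r$ \emph{critical} if $|I_i|\ge2$ for all $i$. For such a set let $e_a$ be the basis of $\Z^I$, and put
\[
\one_i=\sum_{a\in I_i}e_a,\qquad R=\Z[y_a\mid a\in I],\qquad v_i=\prod_{a\in I_i}y_a,\qquad W=\sum_iv_i.
\]
We grade $R$ by $\Z^I/(\one_i-\one_j)$ and consider graded matrix factorizations of $W$. The twist by $\one_i$ is then the shift $[2]$. For $r=1$ and $\phi\in\Z^I$ let
\[
E_\phi=\bigl(R(\lfloor\phi/2\rfloor)\to R(\lceil\phi/2\rceil)\to R(\lfloor\phi/2\rfloor+\one)\bigr),
\]
with monomial maps. For general $r$ take the exterior tensor product. We have
\[
E_\phi(k)=E_{\phi+2k},\qquad E_{\phi+\one_i}\cong E_\phi[1].
\]
For $\phi\le\phi'$ there is a monomial map $E_\phi\to E_{\phi'}$. We write $s_a\colon E_\phi\to E_{\phi+e_a}$, so that $s_a^2=y_a$. Let $\cB_I$ be the thick subcategory generated by the $E_\phi$. For critical $J\subset I$, inverting the $y_b$ with $b\notin J$ gives a localization $\cB_I\to\cB_J$ which sends $E_\phi$ to $E_{\phi|_J}$.

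\begin{lemma}\label{lem:local}
\begin{enumerate}
\item Let $r=1$ and $\delta=\min_a(\phi'_a-\phi_a)$, and let $D\subset I$ be the set where the minimum is attained. If $\phi$ takes both parities on $D$, then $\Hom^*(E_\phi,E_{\phi'})$ is $\Z$ in degree $-\delta$, generated by the monomial map to $E_{\phi'-\delta\one}$. Otherwise it is zero. For general $r$ it is the tensor product of these groups.
\item For $b\in I_i$, the cone of $s_b$ on $E_\phi$ is a shift of $E_{\phi'}$. Here $\phi'$ equals $2\lceil\phi/2\rceil+e_b$ or $2\lfloor\phi/2\rfloor+e_b$ on $I_i$, and equals $\phi$ elsewhere.
\item Fix $o_i\in I_i$. Let $\cG_I$ consist of the $E_\phi$ with all $\phi_{o_i}=0$ and all other entries odd. Morphisms in $\cG_I$ lie in degree zero, and the restricted Yoneda functor from $\cB_I$ to $\cG_I$-modules is fully faithful. For each nonzero $E_\phi$ there is a nonzero morphism to it from a shift of an object of $\cG_I$.
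\end{enumerate}
\end{lemma}

\begin{proof}
(1) In degree $j$ the morphism complex has one summand $\Z$ for each $m\in\{0,1\}$ with $\lfloor(\phi+m)/2\rfloor\le\lfloor(\phi'+m+j)/2\rfloor$. There are two summands for $j\ge-\delta$ and none for $j\le-\delta-2$. For $j=-\delta-1$ there is one if $\phi$ has constant parity on $D$, and none otherwise. Every differential with nonzero source has rank one and saturated image.

(2) The map is injective. Its cokernel is a twist of $R/y_b$ in a single parity.

(3) Kn\"orrer periodicity \cite{Isi,Shi} embeds $\cB_I$ in the graded derived category of $\Z[y_a\mid a\ne o_i]/(v_i/y_{o_i})_i$. It takes $\cG_I$ to the free modules of rank one and each $E_\phi$ to a shifted cyclic module. Full faithfulness over $\Z$ can be checked over the prime fields.
\end{proof}

For critical $J\subset I$ let $K_J$ be the Koszul complex on the $y_a$ with $a\in J$. Let $p_J$ be the point with $y_a=0$ for $a\in J$ and $y_a=1$ otherwise. The next lemma is the usual Hopkins--Neeman argument.

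\begin{lemma}\label{lem:thick}
Over a field, let $\cK$ be a thick subcategory of graded matrix factorizations which is stable under twists. If some $F\in\cK$ has nonzero derived fibre at $p_J$, then $E\otimes K_J\in\cK$ for every $E$. The $E_\phi$ split-generate all graded matrix factorizations.
\end{lemma}

\begin{proof}
Let $O_J$ be the structure sheaf of $\{y_a=0,\ a\in J\}$, on which $W$ vanishes. Each $E\otimes K_J$ is generated by twists of $O_J$, so it suffices to show that $O_J\in\cK$. We use descending induction on $J$. By semicontinuity $F$ has nonzero fibre at $p_{J\cup b}$, so $O_{J\cup b}\in\cK$. The quotient of the category generated by the twists of $O_J$ by these objects inverts the $y_b$ with $b\notin J$. The coordinate ring then becomes a graded field, and $F\otimes K_J$ becomes a nonzero sum of twists and shifts of $O_J$. Hence $O_J\in\cK$.

Every $E$ is supported on the critical locus, so it is split-generated by twists of the $E\otimes K_J$. Every $p_J$ lies in the support of some $E_\phi$. This gives the last assertion.
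\end{proof}

Since $J$ is critical, there is a character $\zeta$ of $\Z^I$ of finite order, trivial on all $\one_i$, with $\zeta(e_a)\ne1$ exactly for $a\in J$. Let $\chi_J(E)$ be the Euler characteristic of the fibre at $p_J$, where a generator $R(k)$ is counted with weight $\zeta(k)$. It is additive in triangles and satisfies $\chi_J(E(k))=\zeta(k)\chi_J(E)$. For an object defined over $\Z$ it does not depend on the coefficient field. Moreover
\begin{equation}\label{eq:chi}
\chi_J(E_\phi)\ne0\quad\text{if $\phi$ has exactly one odd entry in each $I_i$, and these lie in $J$.}
\end{equation}

\subsection{$A$-side category}
We use the following facts about the wrapped Fukaya category $\cW$ of a Weinstein manifold. A Lagrangian is \emph{conical} if the Liouville form vanishes on it.
\begin{itemize}
\item[(W1)] $\cW$ is invariant under Liouville homotopy, compatibly with families of conical or closed exact Lagrangians. It is generated by cocores and satisfies the K\"unneth formula \cite{CDGG,GPS}.
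\item[(W2)] Viterbo restriction to a Weinstein subdomain with Weinstein complement is the localization at the cocores outside the subdomain \cite[Proposition 11.2]{GPS}. It takes a conical Lagrangian to its intersection with the subdomain; see also \cite{AS,Syl}.
\item[(W3)] Suppose a manifold is cut into two Weinstein sectors along $F\times\R$, with $F$ Weinstein. Then its category is the homotopy pushout of theirs over $\cW(F)$. Also $\cW(F\times T^*[0,1])\simeq\cW(F)$ \cite{GPS}.
\item[(W4)] Take coefficients in $\mathbb F_2$ and the grading by orientations. There is a homomorphism from the integral cohomology of middle degree to $K_0(\cW)$ which takes the class of a Lagrangian to its class in $K_0$ \cite{Laz}.
\end{itemize}
Given a free abelian cover, we write $\tW$ for the $\Z$-linear category whose objects are graded lifts of branes and whose morphisms are the chords which lift. Its orbit category under the deck group is $\cW$. The functors above respect the grading by the deck group. A graded functor is an equivalence or a localization if the underlying functor is. So (W1)--(W3) hold for $\tW$.

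The product of pairs of pants attached to $I$ is
\[
U_I=\Bigl\{z\in(\C^*)^I/(\C^*)^r\ \Bigm|\ \textstyle\sum_{a\in I_i}z_a=0\text{ for all }i\Bigr\}.
\]
We use the cover on which the $\log z_a$ are defined. As Stein potential we allow any positive definite quadratic function of $u=\log|z|$, with any centre. These form a convex family whose critical points stay locally in a compact set. Indeed, normalize $\max_{I_i}|z_a|=1$, move each $z_a$ with velocity $u_az_a$, and correct the largest coordinate of each $I_i$ by a bounded amount. This gives a tangent vector with image $u+O(1)$, along which the potential increases when $u$ is large.

For $\phi\in\Z^I$ let $L_\phi$ be the locus $\operatorname{Im}\log z_a=\pi\phi_a$. It is a lift of a real chamber, or is empty, and it is conical for all our potentials. We grade it by the real volume form $d\log z/\bigwedge_id(\sum_{I_i}z_a)$. We fix Floer conventions so that the half-turn chord around $z_a=0$ is a morphism $L_\phi\to L_{\phi+e_a}$; the other convention passes to opposite categories. This chord has degree zero, and $L_{\phi+\one_i}=L_\phi[1]$. The group $\Z^I$ acts on graded branes, with $k$ taking $L_\phi$ to $L_{\phi+2k}$.

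\subsection{Homological mirror symmetry}
\begin{theorem}[Lekili--Polishchuk]\label{thm:LP}
There is a $\Z^I$-equivariant equivalence $\cB_I\simeq\tW(U_I)$ taking $E_\phi$ to $L_\phi$ for all $\phi$.
\end{theorem}

\begin{proof}
By K\"unneth we may take $r=1$. The case $|I|=2$ is that of a point. Otherwise fix $o\in I$ and an order on $I\setminus o$. In \cite{LP} it is proved, over any regular ring, that $\cW(U_I)$ is the derived category of $\{\prod_{a\ne o}y_a=0\}$. The chamber which is negative on an interval $J$ corresponds to $\mathcal O/\prod_Jy_a$, and half-turn chords correspond to the monomial maps. The equivalence comes from an isomorphism of algebras graded by $H_1(U_I)$. This is the assertion for those $\phi$ whose odd entries form an interval or the complement of one.

The equivalences for two orders differ by an autoequivalence which fixes every $E_\phi$ with one odd entry. By Lemma \ref{lem:local}(2), any other nonzero $E_\phi$ is the cone of a map between shifts of objects with fewer odd entries. This map generates a group of rank one, since $E_\phi$ is indecomposable over every field. By induction the autoequivalence fixes all $E_\phi$. Every subset of $I\setminus o$ is an interval for some order, so the theorem follows.
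\end{proof}

\section{Landau--Ginzburg models for complete intersections in abelian varieties}
In this section we describe the tropical data and the two geometries built from them. Throughout, $d=n-r\ge2$.

\subsection{Tropical complete intersections}
Fix a lattice $\Gamma\subset N_\R$ and positive definite symmetric maps $Q_1,\dots,Q_r\colon N_\R\to M_\R$ with $Q_i\Gamma\subset M$. Let $A=A_1\sqcup\dots\sqcup A_r$, where each $A_i$ is a copy of $M$. An element $\gamma\in\Gamma$ acts on $A_i$ by $\gamma a=a+Q_i\gamma$. Let $\rho\colon A\to\R$ be given on $A_i$ by \eqref{eq:heights} plus a $\Gamma$-invariant function. Put $\ell_a(x)=\langle a,x\rangle-\rho(a)$. Let $I_i(x)$ be the set of $a\in A_i$ maximizing $\ell_a(x)$, and let $I(x)=\bigsqcup I_i(x)$.

We assume \emph{general position}: for every $x$ the vectors $(a,e_i)$ with $a\in I_i(x)$, $1\le i\le r$, are linearly independent. The tropical complete intersection is
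\[
\Pi=\{x\in N_\R\mid I(x)\text{ is critical}\}.
\]
It is a $\Gamma$-periodic complex of bounded polytopes. We identify each cell with its set $I(x)$. A critical subset of a cell is again a cell. For $a,b\in A_i$ let $F_{ab}=\{x\mid I_i(x)=\{a,b\}\}$.

\begin{lemma}\label{lem:top}
$\Pi$ is connected and $H^1(\Pi;C)=0$ for every abelian group $C$. Each $\Pi\setminus F_{ab}$ is connected.
\end{lemma}

\begin{proof}
The complement of the $i$-th tropical hypersurface is a disjoint union of bounded convex open sets. This gives a two-term resolution of its constant sheaf. Tensor these resolutions. The constant sheaf of $\Pi$ is then resolved by the constant sheaf of $N_\R$ in degree $0$ and by terms in degrees $-1,\dots,-r$. The latter are locally finite sums of extensions by zero from bounded convex open sets, so they have cohomology only in degree $n$. Hence $H^q(\Pi)=H^q(N_\R)$ for $q<d$.

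The same argument in the convex set $F_{ab}$, with the other $r-1$ hypersurfaces, gives $H^q_c(\Pi\cap F_{ab})=0$ for $q<d$. Therefore $H^0(\Pi)\to H^0(\Pi\setminus F_{ab})$ is onto.
\end{proof}

Write $w=x\log t+2\pi\ii\,x'\in N_\C$. Consider the equations $\sum_{a\in A_i}c_at^{-\rho(a)}e^{\langle a,w\rangle}=0$ for $x$ in a compact set. Assume that $|c_a|\le1$, with equality whenever $a\in I(x)$ for some $x$ in this set.

\begin{lemma}\label{lem:limit}
Let $w_j$ be solutions, for any such coefficients, with $t_j\to\infty$ and $x_j\to x$. Then $x\in\Pi$. After each equation is divided by its largest term, their differentials at $w_j$ are uniformly independent. Every real vector tangent to the cell of $x$ is a limit of tangent vectors to the solution sets at $w_j$.
\end{lemma}

\begin{proof}
Along a subsequence the normalized terms converge to numbers $\hat z_a$. They vanish outside $I(x)$, and on each $I_i(x)$ they sum to zero without all vanishing. The differentials converge to the forms $\sum_{I_i(x)}\hat z_aa$. These are independent by general position, and they vanish on vectors tangent to the cell.
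\end{proof}

So if a level set of a function of $x$ is compact and transverse to all cells, it is a regular level on the solution set for large $t$. The lemma holds equally for $U_I$, where $x=\log|z|/\log t$ and the cells are the cones of the tropical pants.

\subsection{Theta functions}
Fix a homomorphism $\beta\colon\Gamma\to N_\R$ such that $\langle Q_i\gamma,\beta\gamma'\rangle-\langle Q_i\gamma',\beta\gamma\rangle$ is always an integer. Let $G\subset N_\C$ be the lattice of vectors
\[
g=\gamma\log t+2\pi\ii(\beta\gamma+\nu),\qquad\gamma\in\Gamma,\ \nu\in N,
\]
and let $V_t=N_\C/G$. For $\phi\in\R^A$ put
\[
\log z_a(w)=\langle a,w\rangle-\rho(a)\log t+\pi\ii\,\phi_a,\qquad
\theta_i=\sum_{a\in A_i}z_a,\qquad \tH_\phi=\{\theta_1=\dots=\theta_r=0\}.
\]
The condition on $\beta$ is the Riemann relation. It allows us to choose a bounded $\phi=\phi^0$ for which each ratio $z_{\gamma a}(w+g)/z_a(w)$ is independent of $a\in A_i$. Then $\tH=\tH_{\phi^0}$ descends to an intersection $H_t\subset V_t$ of ample divisors, whose classes satisfy $[D_i](g,\nu)=\langle Q_i\gamma,\nu\rangle$. We call the data \emph{split} if $\beta=0$ and $\phi^0=0$.

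By Lemma \ref{lem:limit} and periodicity there is a $t_0$ such that the equations are uniformly transverse for all $t\ge t_0$ and all $\phi$. By the Lefschetz theorem $\tH$ is the universal cover of $H_t$.

\begin{definition}\label{def:model}
A \emph{tropical model} of $H\subset V$ is a smooth family of transverse intersections of ample divisors in abelian varieties joining it to some $H_t\subset V_t$ with $t\ge t_0$.
\end{definition}

\begin{proposition}\label{prop:model}
Tropical models exist in cases (1) and (2) of Theorem \ref{thm:B}. In case (1) one may take the split data of Theorem \ref{thm:A}.
\end{proposition}

\begin{proof}
In a family of intersections of divisors over a connected complex manifold, the transverse members form the complement of an analytic subset. So they can be joined to each other. It remains to put $H$ and some $H_t$ in one family.

(1) Use the family of all divisors of the given classes over the Siegel space. For generic $Q$ the Delaunay decomposition of $M$ is a triangulation. Generic $x_i$ translate the tropical hypersurfaces into general position.

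(2) Let $N$ be the fundamental group of the subtorus. It spans a real form of the universal cover of $V$, and the Riemann relations put $V$ and the $[D_i]$ in the form above with $\log t=1$. Let $\log t$ range over the right half-plane, and take all divisors of the given classes. We have $Q_i\Gamma\subset m M$ for some $m\ge2$. Two vertices of a Delaunay cell cannot be congruent modulo $mM$, for the open segment between them would contain a lattice point. Hence a small generic $\Gamma$-invariant perturbation of $\rho$ triangulates every cell. Now take the $x_i$ generic.

Finally let $r=2$. View the classes as alternating forms $\eta_1,\eta_2$ on $H_1(V;\Q)$. The operator $S=\eta_1^{-1}\eta_2$ is self-adjoint for $\eta_1$, so $\eta_1(u,S^mu)=0$ for all $u$ and $m$. An $S$-invariant isotropic subspace which is not Lagrangian can therefore be enlarged by $\Q[S]u$, for a suitable $u$ orthogonal to it. An $S$-invariant Lagrangian is isotropic for both forms.
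\end{proof}

\begin{remark}\label{rem:fail}
The last argument works for any $r$ if the operators $S_i=\eta_1^{-1}\eta_i$ commute. On the other hand, a common Lagrangian makes the $S_i$ real symmetric matrices, so that $\operatorname{tr}_\C[S_2,S_3]^3=0$. This fails for three general ample classes on $(\C/\Z[\ii])^n$ with $n\ge3$.
\end{remark}

Let $\widehat G$ be the group of elements $g\in G$ equipped with logarithms $\lambda_i(w)$ of the ratios above. It is a central extension of $G$ by $\Z^r$. The identity
\begin{equation}\label{eq:k}
\log z_{\gamma a}(w+g)=\lambda_i(w)+\log z_a(w)+2\pi\ii\,k_g(\gamma a),\qquad a\in A_i,
\end{equation}
defines a Lipschitz function $k_g\in\Z^A$. We let $\widehat G$ act on $\Z^A$ by $g\phi=\phi\circ\gamma^{-1}+2k_g$. The subgroup $N$ lifts to $\widehat G$, with $k_\nu(a)=\langle a,\nu\rangle$. For split data $\Gamma$ also lifts, with $k_\gamma=0$.

\subsection{Landau--Ginzburg $B$-models}
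The cones spanned by the sets $I(x)$ define a smooth separated toric stack $Y$ with potential $W=\sum v_i$. Its critical locus is covered by the charts $Y_I$ of the cells of $\Pi$. By Lemma \ref{lem:thick}, over a field $\cB_I$ is the category of matrix factorizations on $Y_I$ which are equivariant for the subgroup $\{v_1=\dots=v_r\}$ of the torus.

The $\cB_I$ form a constructible sheaf of categories on $\Pi$, and every $\phi\in\Z^A$ gives a global section $E_\phi$. Let $\cP\subset\Z^A$ be the union of the $\widehat G$-orbits of the finitely supported functions. It is countable, and its elements are Lipschitz with finitely many odd values. Let
\[
\cB\subset\lim_I\cB_I
\]
be the thick subcategory generated by the $E_\phi$ with $\phi\in\cP$. These objects are nonzero on finitely many cells, so their morphism complexes are perfect. For a bounded convex open set $P\subset N_\R$, define $\cB(P)$ in the same way, using the cells which meet $P$.

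\begin{lemma}\label{lem:loc}
\begin{enumerate}
\item Let $A'\subset A$ be a finite critical set containing all cells which meet $P$. Then $\cB_{A'}\to\cB(P)$ is a localization. Its kernel is generated by the $E\otimes K_J$, where $J\subset A'$ is critical and is not a cell meeting $P$.
\item For each cell $I$ the functor $\cB\to\cB_I$ is a localization. Its kernel is generated by the $E_\phi$ with $\phi\in\cP$ which vanish on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Morphisms in the limit are computed by the \v Cech complex of a union of charts in $\mathbb A^{A'}$, in which non-critical charts contribute zero. This is also the morphism complex in the quotient by the Koszul objects supported on the complement.

(2) We have $\hom_{\cB_I}(E,F)=\operatorname{colim}_k\hom_\cB(E,F(k))$, over the finitely supported $k\ge0$ vanishing on $I$, because the limit defining the right side is finite. So $\cB_I$ is the quotient by the cones of $y_b=s_b^2$ with $b\notin I$. Now apply Lemma \ref{lem:local}(2).
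\end{proof}

An element $g\in\widehat G$ acts on $\cB$ by permuting the variables and twisting by $k_g$, so that $gE_\phi=E_{g\phi}$. The central subgroup $\Z^r$ acts by even shifts. Hence $G$ acts on the $\Z/2$-folding of $\cB$.

\begin{definition}\label{def:MF}
For $\sigma\in H^2(G;\Lambda^\times)$ let $\MF^\sigma$ be the split closure of the twisted orbit category. It has the objects of $\cB$ and the $\Z/2$-graded morphism complexes
\[
\bigoplus_{g\in G}\hom(E,gF)\otimes\Lambda,
\]
with composition multiplied by a cocycle representing $\sigma$.
\end{definition}

The identification $H^2(V)=H^2(G)$ involves a universal sign. We fix it so that the twist by $T^{\sum[D_i]}$ cancels the extension $\widehat G$ when $T$ is given degree $-2$.

\begin{proposition}\label{prop:smooth}
\begin{enumerate}
\item Suppose the data are split and $\sigma$ is trivial on $N$ and on $\Gamma$. Then $\MF^\sigma\simeq\MF([Y/\Gamma],W)$, where $\gamma$ acts by its toric automorphism followed by the torus element given by the pairing $\sigma(\gamma,\cdot)$ on $N$. For $\sigma=\epsilon T^Q$ this is the action \eqref{eq:action}.
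\item For all data and all $\sigma$, the $\Z/2$-graded category $\MF^\sigma$ is smooth. The same holds with $G$ replaced by a subgroup of finite index.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $\sigma|_N$ is trivial. Taking orbits under $N$ forgets the torus equivariance, and we may view the $E_\phi$ as objects of $\MF^\infty(Y,W)=\lim_I\MF^\infty(Y_I,W)$. Here $\MF^\infty$ denotes the ind-completion on each chart. They are compact because their supports are finite. They generate by the colimit formula in Lemma \ref{lem:loc}(2).

The group $\Gamma$ acts on this category by automorphisms of $Y$ composed with the line bundles $\mathcal O(k_g)$. The objects $\bigoplus_\gamma\gamma E_\phi$ are compact generators of the equivariant category, and their morphisms are those of $\MF^\sigma$. Since $\Gamma$ acts freely on the cells with finitely many orbits, the equivariant category is a finite limit of the $\MF^\infty(Y_I,W)$. Its compact objects are therefore the locally compact ones. This proves (1). The sign of $Q$ in \eqref{eq:action} is forced by our convention, as $\deg v_i=2$.

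For (2), start with $\sigma=1$. Bimodules form the corresponding finite limit of the categories $\MF^\infty(Y_I\times Y_J,W\boxminus W)$, by the Thom--Sebastiani and duality theorems of \cite[Section 4]{Pre}. The $(I,J)$ component of the diagonal bimodule is a sum over $\gamma$ of direct images of line bundles along the maps $Y_I\cap\gamma Y_J\to Y_I\times Y_J$. A summand vanishes unless $I\cap\gamma J$ is critical, so finitely many remain. Each is coherent because $Y$ is separated. So the diagonal is compact.

For any $\sigma$, the $G$-graded bimodules over the orbit category are the $G$-equivariant bimodules over the folded category $\cB\otimes\Lambda$, since the cocycle cancels under conjugation. A graded bimodule is compact if and only if it is compact as an ungraded one. So smoothness means that the diagonal of $\cB\otimes\Lambda$ is compact among equivariant bimodules. This condition does not involve $\sigma$, and it passes to subgroups of finite index.
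\end{proof}

\section{Local equivalences}
In this section we prove HMS for bounded pieces of the cover. The statement is a form of \cite[Theorem B]{MSZ}. We need the gradings and the images of the real Lagrangians, which are not given there, so we give an independent proof.

Fix a positive definite form $Q$ on $N_\R$; in the setting of Theorem \ref{thm:A} it is the polarization. Let $P=\{Q(x)<c\}$, with boundary transverse to all cells. Let $A'\subset A$ be finite and contain every $I(x)$ with $x\in\overline P$. Assume that each $A'_i$ affinely generates $M$. For $\phi\in\R^{A'}$ let
\[
Z_\phi=\Bigl\{w\in N_\C/2\pi\ii N\ \Bigm|\ x\in\overline P,\ \textstyle\sum_{a\in A'_i}z_a(w)=0\text{ for all }i\Bigr\},
\]
with potential $Q(x)$ and with its $N$-cover. For large $t$ these form a family of Stein domains, by Lemma \ref{lem:limit}. Fix a base point $\phi^*$. For integral $\phi$, the locus $w\in N_\R$ is a conical brane in the cover of $Z_\phi$. Let $L_\phi\in\tW(Z_{\phi^*})$ be its transport.

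\begin{theorem}\label{thm:local}
For large $t$ there is an $N$-equivariant equivalence $\cB(P)\simeq\tW(Z_{\phi^*})$ over $\Z$ which takes $E_\phi$ to $L_\phi$.
\end{theorem}

The theorem is the combination of Propositions \ref{prop:kernel} and \ref{prop:slice} below.

\subsection{Subdomains of products of pants}
Put $U=U_{A'}$. The sublattice $N\subset\Z^{A'}/\Z^r$ is primitive, so the ambient torus of $U$ splits as $(N\otimes\C^*)\times S$. Use coordinates $(x,p)$ on its rescaled logarithmic space, chosen so that $p=0$ is the image of $x\mapsto(\ell_a(x))_a$. Let $\alpha$ be the angle on $S$. The $Z_\phi$ are the fibres of $U\cap\{x\in\overline P\}\to S$ over $p=0$. General position says that $p=0$ is transverse to the cones of the tropical pants. Put
\[
\psi_C=Q(x)+C|p|^2,\qquad\Omega_C=U\cap\{\psi_C\le c\}.
\]

\begin{lemma}\label{lem:regular}
The level $\psi_C=c$ is regular on $U$ whenever both $C$ and $t$ are large.
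\end{lemma}

\begin{proof}
Otherwise there are critical points $(x_j,p_j)$ with $C_j,t_j\to\infty$. Then $p_j\to0$, and we may assume that $x_j\to x$. If $C_j|p_j|\to\infty$, the normalized $d\psi_{C_j}$ subconverge to a nonzero combination of the $dp$. This does not vanish on the cone through $(x,0)$. If $C_j|p_j|$ stays bounded, then $x\in\partial P$. In that case $d\psi_{C_j}$ subconverges to a form which restricts to $dQ\ne0$ on the cell of $x$. Both cases contradict Lemma \ref{lem:limit}.
\end{proof}

\begin{proposition}\label{prop:kernel}
For fixed large $C$ and then large $t$, Viterbo restriction induces a $\Z^{A'}$-equivariant equivalence $\cB(P)\simeq\tW(\Omega_C)$. It takes $E_\phi$ to $L_\phi\cap\Omega_C$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:LP} and (W2) we have a localization $\cB_{A'}\to\tW(\Omega_C)$. Its kernel $\cK$ is generated by the lifts of the cocores outside $\Omega_C$. We first determine $\cK$ over a field. Let $J\subset A'$ be critical, and choose $\zeta$ and $\phi$ as in \eqref{eq:chi}.

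\emph{Suppose $J$ is a cell meeting $P$.} Take a small ball inside $\{\psi_C<c\}$, centred at a point $(x,0)$ with $I(x)=J$. For large $t$ it cuts out a Stein subdomain of $\Omega_C$. Indeed, a regularized maximum of the two quadratic functions, after rescaling, has both domains as sublevel sets. By Lemma \ref{lem:limit} we can scale to zero the terms outside $J$ in the equations. The subdomain then completes to $U_J\times(\C^*)^{A'\setminus J}$. So we get an equivariant functor $\tW(\Omega_C)\to\cB_J$ which takes $L_\phi$ to $E_{\phi|_J}$. On the image of $E_\phi\otimes K_J$, the function $\chi_J$ takes the value
\[
\chi_J(E_\phi)\prod_{a\in J}\bigl(1-\zeta(e_a)^{-1}\bigr)\ne0.
\]
Hence $E_\phi\otimes K_J\notin\cK$. By Lemma \ref{lem:thick}, every object of $\cK$ has zero fibre at $p_J$.

\emph{Suppose $J$ is not a cell meeting $P$.} The closed cone on which all $z_a$ with $a\in J$ are dominant is then disjoint from $\{\psi_C\le c\}$, as $C$ is large. The variety $U$ is the complement of a normal crossing divisor $\bigcup\{z_a=0\}$ in a product of projective spaces. As $t\to\infty$, the domain $\Omega_C$ enters every neighbourhood of $\Delta=\bigcup_{a\in J}\{z_a=0\}$.

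The local system $\C_\zeta$ on $U$ has nontrivial monodromy around each component of $\Delta$. So its derived direct image on the compactification vanishes along $\Delta$. Consequently every class in $H^*(U;\C_\zeta)$ vanishes near $\Delta$, and hence on $\Omega_C$ for large $t$. The same holds for $\zeta^{-1}$.

Let $U'\to U$ be the finite cover defined by $\zeta$, and consider
\[
\kappa=\sum_h\zeta(h)^{-1}[hL_\phi]\in H^{\dim_\C U}(U';\C),
\]
where $h$ runs over the deck group. This class vanishes on the preimage of $\Omega_C$. So it is a linear combination of the classes of cocores outside that preimage. The function $\chi_J$ is defined on $K_0(\cW(U'))$, because the fibre functor at $p_J$ passes to the orbit category under $\ker\zeta$. By (W4) it gives a linear form on cohomology, and this form is nonzero on $\kappa$ by \eqref{eq:chi}. So some cocore in $\cK$ has $\chi_J\ne0$. We showed this over $\mathbb F_2$, but $\chi_J$ does not depend on the field. By Lemma \ref{lem:thick}, $\cK$ contains all $E\otimes K_J$.

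By Lemma \ref{lem:loc}(1), over every field $\cK$ is the kernel of $\cB_{A'}\to\cB(P)$. Now a complex of abelian groups is acyclic if it is so over every prime field. Applied to endomorphism complexes, this shows that Viterbo restriction factors through $\cB(P)$ over $\Z$. Applied to the cones of the maps on morphisms, it shows that the induced functor is fully faithful.
\end{proof}

\subsection{Slicing}
\begin{proposition}\label{prop:slice}
There is an $N$-equivariant equivalence $\tW(Z_{\phi^*})\simeq\tW(\Omega_C)$ which takes $L_\phi$ to $L_\phi\cap\Omega_C$.
\end{proposition}

\begin{proof}
Keep $t$ fixed. By Lemma \ref{lem:regular} we may increase $C$. Up to a constant factor the Liouville form is $\lambda_Q+2C\,p\,d\alpha$, where $\lambda_Q$ comes from $Q(x)$.

For small $\delta$, the region $B=U\cap\{x\in\overline P,\ |p|\le\delta\}$ is a bundle of Stein domains over its image in $S$. Trivialize it along the rays in $p$, compatibly with complex conjugation. Let $\lambda^s$ be the pullback of $\lambda_Q$ under $p\mapsto sp$, for $s\in[0,1]$. For large $C$ all the forms $\lambda^s+2C\,p\,d\alpha$ are Liouville forms. Up to $O(1/C)$, their Liouville fields are the sum of the fibrewise Liouville field and the horizontal lift of $p\,\partial_p$. So they point out of $B$ if $\delta$ is small and $C$ is large.

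For $s=1$ the field has no zeros in $B\setminus\Omega_C$. Indeed, at such a point either $x$ is near $\partial P$ or $|p|\gg1/C$. So $B$ and $\Omega_C$ have the same completion. For $s=0$ we get the manifold
\[
\bigl(\mathcal Z\times\R^{\dim S},\ \lambda^0+2C\,p\,d\alpha\bigr),
\]
where $\mathcal Z$ is the total space of the $Z_\phi$ over the compact torus of angles. Call this the suspension of the family. The real loci stay conical throughout. At $s=0$ each becomes the product of the real locus of a fibre with $\R^{\dim S}$.

Suppose that $\dim S=1$. After a homotopy the family is constant near two points of the circle. Cutting there gives two sectors, each deformation equivalent to $Z_{\phi^*}\times T^*[0,1]$. By (W3), $\tW$ of the suspension is the homotopy colimit of a zigzag of copies of $\tW(Z_{\phi^*})$. The zigzag is indexed by the lifted decomposition of the real line, and its arrows are the transport equivalences. So each copy maps by an equivalence, which sends a conical Lagrangian in a fibre to its product with $\R$.

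In general the suspension over a torus is an iterated suspension over circles. Each stage is glued from Weinstein sectors, so the same argument applies at each stage. All the functors respect the grading by $N$.
\end{proof}

\section{Gluing equivalences}
In this section we pass from bounded pieces to the whole universal cover, and then make the equivalence equivariant.

\subsection{Lagrangians in the universal cover}
Give $N_\C$ the K\"ahler form $\omega_Q=\langle Q\,dx,dx'\rangle$. Consider the manifolds $\tH_\phi$ for $t\ge t_0$ and Lipschitz $\phi$. On $\tH_\phi$, the derivative of $\theta_i$ in a direction $\dot\phi$ is $\pi\ii\sum_a(\dot\phi_a-\dot\phi_b)z_a$ for any $b\in A_i$. If $z_b$ is the largest term, this is at most a constant times $|z_b|$. The same holds for the derivative in $t$. By uniform transversality, symplectic parallel transport is given by vector fields which are bounded, together with their derivatives. So it is complete, and it commutes with $N$.

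For integral $\phi$ the real locus $\tH_\phi\cap N_\R$ is an exact Lagrangian. It is stably framed by the $d\theta_i$ and graded by the volume form $dw/d\theta_1\cdots d\theta_r$. Let $L_\phi\subset\tH$ be its transport along the segment from $\phi$ to $\phi^0$. For $\phi\in\cP$ it is closed, since the real locus stays near the regions where the finitely many negative terms dominate.

As $\tH$ is simply connected, exactness does not depend on the primitive. Take any family of closed exact Lagrangians over a path of parameters. Parallel transport turns it into an exact isotopy in one fibre. So up to Hamiltonian isotopy $L_\phi$ does not depend on how it is transported.

The logarithms $\lambda_i$ lift the action of $G$ to an action of $\widehat G$ on graded branes, in which $\Z^r$ acts by even shifts. By \eqref{eq:k}, the element $g$ carries the real locus for $\phi$ to an imaginary translate of the real locus for $g\phi$. Translating back gives a family as above. Hence
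\begin{equation}\label{eq:gL}
gL_\phi\cong L_{g\phi},\qquad\phi\in\cP.
\end{equation}

Now let $(H,\omega)$ be as in Theorem \ref{thm:B}. By Moser's theorem we may assume that $\omega$ is translation invariant. Join it to $(H_t,\omega_Q)$ through the tropical model, using invariant K\"ahler forms. On the universal covers these forms have primitives of linear growth. So the Moser vector field has linear growth and is complete. We use it to transport the $L_\phi$. The relation \eqref{eq:gL} persists, since its two sides are again joined by a path of closed exact Lagrangians.

In either case let $\cC$ be the $\Z$-graded category over $\Z$ generated by the $L_\phi$ with $\phi\in\cP$. We use Floer data pulled back from $H$, so that $\widehat G$ acts on $\cC$. By the maximum principle, the subcategory on finitely many of these objects can be computed in any regular sublevel set of a Stein potential containing them. It is therefore constant in the families above.

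Let $\Bbbk$ be an ultrapower of $\Z$ over a nonprincipal ultrafilter on $\mathbb N$. It is a domain of characteristic zero and of the cardinality of the continuum, so it embeds in $\C$. Its only units are $\pm1$. From now on $\cB$ and $\cC$ have coefficients in $\Bbbk$.

\begin{proposition}\label{prop:global}
There is an equivalence $\Phi\colon\cB\to\cC$ with $\Phi E_\phi\cong L_\phi$ for all $\phi\in\cP$. For $(H_t,\omega_Q)$ it can be chosen $N$-equivariant. In that case, given a bounded $\phi^*\in\Z^A$, it can be chosen to identify the modules $\hom(-,E_{\phi^*})$ and $\hom(-,L_{\phi^*})$.
\end{proposition}

\begin{proof}
Take a finite subset of $\cP$. Choose $P$ so large that it contains the supports of these $E_\phi$ and the corresponding real loci. Then morphisms out of the $E_\phi$ can be computed in $\cB(P)$. Transport to a large $t$ and to the base point $\phi^*$. Over $\overline P$, scale to zero the terms outside $A'$. By Lemma \ref{lem:limit} this is a homotopy of Stein domains, along which the real loci stay conical. It identifies our Lagrangians with the $L_\phi$ in $Z_{\phi^*}$, and $L_{\phi^*}$ with the real locus of $Z_{\phi^*}$. So Theorem \ref{thm:local} gives all the assertions over $\Z$ for the given finite set and its $N$-translates.

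All morphism complexes are perfect, so we may fix $A_\infty$-models of $\cB$, $\cC$ and the modules in which they are free of finite rank. Exhaust $\cP$ by finite sets. Each structure constant of the resulting functors gives a sequence of integers, and hence an element of $\Bbbk$. Each $A_\infty$-equation involves finitely many structure constants, so it holds in $\Bbbk$. The same applies to the module maps, and to contracting homotopies for the cones of the linear terms. This defines $\Phi$. For general $(H,\omega)$, use the transport above on each finite set.
\end{proof}

\subsection{Rigidity}
\begin{theorem}\label{thm:rigid}
Let $\Psi$ be an autoequivalence of $\cB$ with $\Psi E_\phi\cong E_\phi$ for all $\phi\in\cP$. Then the space $\Iso(\id,\Psi)$ of natural isomorphisms is discrete and is a torsor under $\Bbbk^\times=\{\pm1\}$.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to signs.} By Lemma \ref{lem:loc}(2), $\Psi$ descends to compatible autoequivalences $\Psi_I$ of the $\cB_I$, which fix every $E_\phi$. We have $\Iso(\id,\Psi)=\lim_I\Iso(\id,\Psi_I)$. By Lemma \ref{lem:local}(3) the identity of $\cB_I$ is the left Kan extension of the inclusion of $\cG_I$. So a natural transformation $\id\to\Psi_I$ is the same as its restriction to $\cG_I$. There it is an ordinary natural transformation, since all morphisms have degree zero.

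Call a family of isomorphisms $\eta_{I,\phi}\colon E_\phi\to\Psi_IE_\phi$ in the cohomology categories \emph{flat} if it commutes with the maps $s_a$, with the isomorphisms $E_{\phi+\one_i}\cong E_\phi[1]$, and with restriction between cells. By Lemma \ref{lem:local}(1) a flat family commutes with all morphisms between the $E_\phi$. So it defines a natural transformation $\id\to\Psi_I$ for each $I$. The value of this transformation on every $E_\phi$ is $\eta_{I,\phi}$, because a nonzero $E_\phi$ receives a nonzero map from $\cG_I$ and all groups have rank at most one. Hence $\Iso(\id,\Psi)$ is the set of flat families.

\emph{Step 2: a local system.} For $\xi\in\R^A$, the vectors $\lfloor\xi+u\rfloor|_{I_i}$ with $u\in\R$ form a chain in $\Z^{I_i}$ which is invariant under adding $\one_i$. Say that $\phi$ is \emph{adapted} to $\xi$ on $I$ if $\lfloor\phi/2\rfloor$ and $\lceil\phi/2\rceil$ lie in these chains. A vector $k$ lies in the chain exactly when
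\[
|(\xi_a-k_a)-(\xi_b-k_b)|<1\quad\text{for all }a,b\in I_i.
\]
So for fixed $\phi$ and $I$, being adapted is a convex open condition on $\xi$. Let $\cD_I(\xi)\subset\cB_I$ be the thick subcategory generated by the adapted $E_\phi$.

For $r=1$, write a period of the chain as $k^0<\dots<k^m=k^0+\one$. The objects $E_{k^0+k^j}$ with $0<j<m$ generate $\cD_I(\xi)$, since the other adapted objects are shifts of these or of cones between them. By Lemma \ref{lem:local}(1) their morphisms form the path category of a linear quiver. For general $r$ we get the incidence category of a product of such quivers. This poset has a least element if it is nonempty.

It follows that, when $\cD_I(\xi)\ne0$, the isomorphisms from the inclusion of $\cD_I(\xi)$ to its composite with $\Psi_I$ form a $\Bbbk^\times$-torsor $\tau_I(\xi)$. An element of this torsor is determined by its value on any nonzero adapted $E_\phi$. For $J\subset I$, the functor $\cD_I(\xi)\to\cD_J(\xi)$ is the localization which collapses some steps of the chains. Thus $\tau(\xi)$ is a local system on the closed subcomplex of $\Pi$ where $\cD_I(\xi)\ne0$.

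\emph{Step 3: crossing walls.} Fix $\xi^0$ whose entries are distinct modulo $\Z$. We only consider those $\xi$ which differ from $\xi^0$ in finitely many entries. A \emph{wall} is a hyperplane $\xi_a-\xi_b\in\Z$, where $a,b\in A_i$ lie in a common cell. Call $\xi$ generic if it lies on no wall. Then $\tau(\xi)$ is defined on all of $\Pi$, and by Lemma \ref{lem:top} its sections form a $\Bbbk^\times$-torsor. Choose a section for $\xi^0$. The local systems $\tau(\xi)$ and $\tau(\xi^0)$ coincide outside finitely many cells. Call a section of $\tau(\xi)$ \emph{normalized} if it agrees with the chosen one outside finitely many cells. There is at most one.

Let $\xi$ lie on exactly one wall, given by $a$ and $b$, and let $\xi^\pm$ be nearby generic points on its two sides. Then $\cD_I(\xi)\subset\cD_I(\xi^\pm)$, and $\tau(\xi)$ is defined on $\Pi\setminus F_{ab}$. This set is connected by Lemma \ref{lem:top}. So a normalized section for $\xi^+$ restricts to a section of $\tau(\xi)$, and this extends to a normalized section for $\xi^-$. Any two generic points are joined by a path which crosses finitely many walls, one at a time. Hence normalized sections exist for all generic $\xi$.

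If $E_\phi$ is nonzero on $I$, define $\eta_{I,\phi}$ by evaluating the normalized section for any generic $\xi$ to which $\phi$ is adapted on $I$. Two such $\xi$ are joined by a path as above along which $\phi$ stays adapted, by convexity. At each wall $E_\phi$ lies in the common subcategory, so the value does not change.

The family is flat. Indeed, the floors and ceilings of half of $\phi$, $\phi+e_a$ and $\phi+\one_i$ lie in one chain for each index, so these three are adapted to a common $\xi$. Compatibility with restriction holds because we evaluated sections. Conversely, the same wall-crossing shows that a flat family is determined by the section of $\tau(\xi^0)$ which it defines.
\end{proof}

\subsection{Equivariance}
\begin{corollary}\label{cor:equiv}
The equivalence $\Phi$ is unique up to isomorphism. There is a class $\epsilon\in H^2(G;\{\pm1\})$ such that $\Phi$ is equivariant once the action on $\cB$ is twisted by $\epsilon$.
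\end{corollary}

\begin{proof}
By Proposition \ref{prop:global} and Theorem \ref{thm:rigid}, the equivalences taking each $E_\phi$ to $L_\phi$ form a connected groupoid with automorphism group $\{\pm1\}$ and no higher homotopy. By \eqref{eq:gL}, $\widehat G$ acts on it by conjugation. The subgroup $\Z^r$ acts by the same shifts on both categories, so its action on the groupoid is canonically trivial. Choose isomorphisms $g\Phi\cong\Phi g$ compatible with this trivialization. Their failure to be multiplicative is a $2$-cocycle on $G$ with values in $\{\pm1\}$, and there are no further coherence conditions.
\end{proof}

\section{HMS for complete intersections in abelian varieties}
In this section we divide by the deck group and prove the main theorems.

\subsection{Orbit categories}
Each $L_\phi$ with $\phi\in\cP$ is closed and exact in $\tH$, and it embeds in a sufficiently deep finite cover of $H$. So it defines an object of $\Fuk(H)$. Let $\cA$ be the subcategory which these objects split-generate.

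\begin{proposition}\label{prop:orbit}
$\cA\simeq\MF^\sigma$ for $\sigma=\epsilon T^{[\omega]}$.
\end{proposition}

\begin{proof}
Polygons in $H$ lift to $\tH$. So the Floer complex of the images of $L$ and $L'$ is the finite sum $\bigoplus_g\hom_\cC(L,gL')\otimes\Lambda$, and the operations are those of $\cC$ weighted by area.

Use the primitive $\frac12\omega(w,dw)$ of $\omega$. Its pullback under $g$ differs from it by $dh_g$, where $h_g(w)=\frac12\omega(g,w)$. Use $h_g$ to carry primitives from $L$ to $gL$. The primitives on $g(g'L)$ and on $(g+g')L$ then differ by the constant $\frac12\omega(g,g')$. Rescale each Floer generator by $T$ to the power of its action. By Stokes' theorem the areas disappear, except for this constant. So $\cA$ is the orbit category of $\cC$, twisted by a cocycle whose commutator pairing is $T^{[\omega]}$.

The sign agrees with our convention. For $[\omega]=\sum[D_i]=-c_1(H)$, areas and indices are proportional and $T$ has degree $-2$. Now apply Corollary \ref{cor:equiv}, with an embedding $\Bbbk\subset\C$.
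\end{proof}

\subsection{Generation}
We use the standard properties of the open--closed map $\mathcal{OC}\colon HH_*(\cA')\to QH^*$ of a closed symplectic manifold, for a subcategory $\cA'$ generated by embedded branes. It is a map of $QH^*$-modules. It takes the Mukai pairing to the Poincar\'e pairing, up to sign. If its image contains the unit, then $\cA'$ split-generates \cite{Abo}. See \cite{Gan}, whose appendix proves the second property in the absence of discs and spheres, and see also \cite{San,AFOOO}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
In view of Propositions \ref{prop:model} and \ref{prop:orbit}, it remains to show that every brane $K$ lies in $\cA$. The category $\cA$ is smooth by Proposition \ref{prop:smooth}, so finitely many $L_\phi$ split-generate it. Choose a finite cover $H'\to H$ in which all lifts of these $L_\phi$ and of $K$ are embedded. The lifts of the $L_\phi$ generate a subcategory $\cA'\subset\Fuk(H')$. It is the orbit category for a subgroup of finite index in $G$, so it is smooth and proper. Its Mukai pairing is therefore nondegenerate \cite{Shk}.

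Thus the image of $\mathcal{OC}$ is an ideal on which the Poincar\'e pairing is nondegenerate. There are no holomorphic spheres, so $QH^*(H')$ is the ordinary cohomology ring. The ideal contains the point class, which is the image of the top class of a nonempty $L_\phi$. Hence it contains a class with nonzero component in $H^0$. Such a class is invertible, so $\cA'$ split-generates.

Now push forward to $H$. In characteristic zero $K$ is a summand of the pushforward of its preimage. So $K\in\cA$.
\end{proof}

\subsection{The commutative mirror}
\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:model} and Moser's theorem we may take $(H,\omega)=(H_t,\omega_Q)$ with split data. The form $\omega_Q$ vanishes on $N$ and on $\Gamma$, and it pairs them by $Q$. By Theorem \ref{thm:B} and Proposition \ref{prop:smooth}(1), it suffices to show that $\epsilon$ is trivial on $N$ and on $\Gamma$. It is trivial on $N$ because $\Phi$ can be chosen $N$-equivariant.

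Since $d\ge2$, any two elements of $\Gamma$ lie in a primitive sublattice $\Gamma'$ of rank $d$. So it is enough to show that $\epsilon|_{\Gamma'}$ is trivial. Let $\mu_1,\dots,\mu_r$ be a basis of the linear forms on $N_\R$ which vanish on $\Gamma'$. For $a\in A_i$ put $\phi^*_a=1$ if $\mu_i(Q_i^{-1}a)>0$, and $\phi^*_a=0$ otherwise. This function is $\Gamma'$-invariant. So $E_{\phi^*}$ is $\Gamma'$-equivariant. The brane $L_{\phi^*}$ is also equivariant, because its framing, its grading and the parallel transport defining it are invariant.

By Proposition \ref{prop:global} and uniqueness, $\Phi$ identifies the two modules which these objects define. Comparing their equivariant structures gives automorphisms of the first module, indexed by $\Gamma'$, whose coboundary is $\epsilon|_{\Gamma'}$. On each cell where $E_{\phi^*}$ is nonzero, such an automorphism is a sign. So it defines a locally constant function on the support $\Sigma\subset\Pi$ of $E_{\phi^*}$. Hence $\epsilon|_{\Gamma'}$ dies in $H^2(\Gamma';H^0(\Sigma;\mathbb F_2))$, and therefore in $H^2(\Sigma/\Gamma';\mathbb F_2)$.

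The set $\Sigma$ is the zero set of the $\Gamma'$-invariant map $f=(f_1,\dots,f_r)$, where
\[
f_i=\max_{a\in A_i,\ \phi^*_a=1}\ell_a-\max_{a\in A_i,\ \phi^*_a=0}\ell_a.
\]
The function $f_i$ has the sign of $\mu_i$ wherever $|\mu_i|$ is large. So on $N_\R/\Gamma'\cong(S^1)^d\times\R^r$, the pullback under $f$ of the Thom class of $0\in\R^r$ generates $H^r_c$. Multiplication by this class is injective on $H^*(\Gamma';\mathbb F_2)$, and it factors through restriction to $\Sigma/\Gamma'$. Hence $\epsilon|_{\Gamma'}$ is trivial.
\end{proof}

\end{document}
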